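\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\dimS}{\operatorname{dim_{S}}}
\newcommand{\dimUB}{\operatorname{\overline{dim}_{B}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\numberwithin{equation}{section}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
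\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\begin{document}
\title[$C^1$-stable intersections of Cantor sets]
{The optimal dimension constraint for $C^1$-stable intersections of Cantor sets in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regular Cantor sets in $\R^d$ can have $C^{1+\alpha}$-stable intersection as soon as their dimensions add up to more than $d$. We show that in the $C^1$ topology the relevant quantities are the integer parts of the dimensions. If the integer parts of the singularity dimensions add up to less than $d$, then an arbitrarily small $C^1$ perturbation makes the two sets disjoint. No conformality, bunching or domination is assumed. This extends Moreira's theorem from the line to all dimensions, and shows that the range of dimensions reached by blenders is optimal.

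For a $C^1$-generic pair, the topological dimension of the arithmetic difference is at most the sum of the integer parts of the upper box dimensions. The main tool is a factorization of gradients of convex functions into maps which are close to the identity in an arbitrary prescribed sequence of Euclidean norms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K,K'\subset\R^d$ be regular Cantor sets, that is, Cantor sets generated by expanding maps with Markov partitions. Their arithmetic difference
\[
K-K'=\{t\in\R^d:\ K\cap(K'+t)\neq\emptyset\}
\]
records the translations which make them meet. The pair has \emph{$C^r$-stable intersection} if the sets meet after every $C^r$-small perturbation of the generating maps. In that case $K-K'$ has interior points. Since the work of Newhouse \cite{Ne}, such pairs have been a basic source of robustly non-hyperbolic dynamics, and one wants to know how large their members must be.

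A small translation separates the sets when $\dimUB K+\dimUB K'<d$, where $\dimUB$ is the upper box dimension. Nassiri and Zareh Bidaki \cite{NZ2} proved that this constraint is optimal in the $C^{1+\alpha}$ topology: all $p,q\in(0,d)$ with $p+q>d$ are the dimensions of a $C^{1+\alpha}$-stably intersecting pair. The $C^1$ topology behaves differently. Moreira \cite{Mo} proved that there are no $C^1$-stable intersections on the line, whereas Asaoka \cite{As} constructed them in higher dimensions.

This paper determines the constraint in the $C^1$ topology for every $d$. We measure size by Falconer's \emph{singularity dimension} $\dimS$, the zero of the subadditive pressure (see \S\ref{sec:pre}). It equals the Hausdorff and box dimensions for conformal Cantor sets, and it is the affinity dimension for affine ones. We write $\fl{x}$ for the integer part of $x$.

\begin{theoremain}\label{thm:A}
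Let $K,K'\subset\R^d$ be regular Cantor sets such that
\[
\fl{\dimS K}+\fl{\dimS K'}<d .
\]
Then there are disjoint regular Cantor sets $\tilde K,\tilde K'$ arbitrarily $C^1$-close to $K,K'$.

On the other hand, if $p,q\in(0,d)$ satisfy $p>k$ and $q>d-k$ for some integer $k$, then there is a pair of affine Cantor sets with $C^1$-stable intersection whose singularity, Hausdorff and box dimensions are $p$ and $q$.
\end{theoremain}

Thus the set of dimension pairs in $(0,d)^2$ which allow $C^1$-stable intersection is, up to its boundary, the staircase $\fl p+\fl q\ge d$. In the plane, for instance, sets of dimensions $0.99$ and $1.99$ can always be separated, while sets of dimensions $1.01$ and $1.01$ can meet stably. The examples of \cite{NZ2} have affinity dimensions $p$ and $q$, so none of those below the staircase is $C^1$-stable. A regular Cantor set with $\dimS K<1$ has no $C^1$-stable intersection with any regular Cantor set (Remark \ref{rem:less}).

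The new part of Theorem \ref{thm:A} is its first assertion. The second is essentially due to Asaoka, whose examples are pairs of transverse blenders in the sense of Bonatti and D\'iaz \cite{BD}. We include a short proof of it in order to prescribe the dimensions. The other known methods produce stable intersections only in finer topologies. These are the gap lemma \cite{Ne}, the recurrent compact sets of Moreira and Yoccoz \cite{MY}, their complex version \cite{AMZ}, and the covering criterion \cite{NZ1,NZ2}. In the opposite direction, Ures \cite{Ur} showed that $C^1$-generic regular Cantor sets on the line have zero thickness. Moreira's theorem, the closest predecessor of ours, also says that their differences are generically Cantor sets. Our second result extends this statement, and it is expressed in terms of box dimension.

\begin{theoremain}\label{thm:B}
For a $C^1$-generic pair $(K,K')$ of regular Cantor sets in $\R^d$, the topological dimension of $K-K'$ is at most
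\[
\fl{\dimUB K}+\fl{\dimUB K'} .
\]
If this number is less than $d$, then $K\cap K'=\emptyset$ and $K-K'$ is nowhere dense.
\end{theoremain}

We take two ideas from \cite{Mo}. A large deformation of $K$ at a small scale can be spread over a long wandering orbit segment, and such segments exist because only boundedly many points of $K\cap K'$ can share an image. On the line the deformation enlarges gaps, which have definite size and look the same at all times. Neither fact survives in higher dimensions. Cylinders are long and thin, and the part of the deformation made at time $j$ must be small in the norm pulled back by the $j$-th iterate. These norms can be exponentially distorted with respect to one another, without any common invariant structure.

Three results replace the one-dimensional geometry. Lemma \ref{lem:sep} says that a set with small $(k+1)$-dimensional projections can be moved off a set with small $(d-k)$-dimensional projections by the gradient of a convex function. This is where integers enter. Lemma \ref{lem:fac} associates with \emph{any} finite sequence of Euclidean norms a single norm in which all such gradients can be spread along the sequence, at logarithmic cost. We cannot choose this norm, so we need small projections in all ellipsoids at once. Proposition \ref{prop:sparse} obtains this by a random perturbation.

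The singularity dimension is an upper bound for the box dimension, and special non-conformal sets have smaller box dimension. We leave the following question open.

\begin{question}
Does every pair with $C^1$-stable intersection, and not only the generic one, satisfy $\fl{\dimUB K}+\fl{\dimUB K'}\ge d$?
\end{question}

\section{Preliminaries}\label{sec:pre}

We use the following notation.
\begin{itemize}
\item $B_\delta(Y)$ is the $\delta$-neighborhood of a set $Y$, and $|Y|$ is its Lebesgue measure. The ball of radius $\delta$ about the origin is $B_\delta$.
\item $\cN(Y,\delta)$ is the least number of sets of diameter at most $\delta$ which cover $Y$. Thus $\dimUB Y=\limsup_{\delta\to0}\log\cN(Y,\delta)/\log(1/\delta)$.
\item $(\Sigma,\sigma)$ is a one-sided topological Markov chain on an alphabet with $A\ge2$ letters. All words are admissible. We write $\omega|t=\omega_0\dots\omega_{t-1}$, and call $[w]\subset\Sigma$ a $t$-cylinder if $|w|=t$.
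\item $C$ denotes constants which may change from line to line. They never depend on the large parameter $n$ of \S\S\ref{sec:main}--\ref{sec:random}.
\end{itemize}

\begin{definition}[Regular Cantor sets]
Let $F=(f_a)$ be a family of $C^1$ diffeomorphisms of $\R^d$, indexed by the alphabet and affine outside a ball. Suppose that
\[
\nu|v|\le|Df_a(x)v|\le\mu|v|,\qquad 0<\nu<\mu<1 .
\]
Let $\pi:\Sigma\to\R^d$ be the bounded solution of $\pi(\omega)=f_{\omega_0}(\pi\sigma\omega)$, and put $K_w=\pi[w]$. If the sets $K_a$ are pairwise disjoint, then $K=\pi(\Sigma)$ is the \emph{regular Cantor set} generated by $F$. It is \emph{smooth} if the $f_a$ are $C^\infty$. Two such sets with the same $\Sigma$ are $C^r$-close if their generators are.
\end{definition}

This is the usual notion, written in terms of inverse branches: the expanding map is $g=f_a^{-1}$ near $K_a$. Indeed, after a Markov partition of a given $g$ is sufficiently refined, each inverse branch is $C^1$-close to an affine map on a ball containing its domain, so it extends to $\R^d$ as above. Fixed cut-off functions convert small perturbations of $F$ into small perturbations of $g$, and conversely. Only the maps near $K$ matter, so perturbations may always be cut off outside a fixed ball. \emph{Generic} refers to the resulting Baire space.

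Write $f_w=f_{w_0}\circ\dots\circ f_{w_{t-1}}$. There is $\delta_0>0$ such that
\begin{equation}\label{eq:holder}
\delta_0\nu^j\le|\pi\omega-\pi\omega'|\le\delta_0^{-1}\mu^j
\qquad\text{if $\omega,\omega'$ first differ at index $j$.}
\end{equation}
We choose $\mu,\nu,\delta_0$ to be valid on a $C^1$ neighborhood of $F$. If the $f_a$ have bounded derivatives of orders $1,\dots,r$, then so do the $f_w$, uniformly in $w$. This follows by induction on $r$ from the chain rule and $\mu<1$.

\begin{definition}[Singularity dimension \cite{F1,F2}]
For a matrix $L$ and an integer $0\le q\le d$, let $\varphi^q(L)=\|\bigwedge^qL\|$ be the product of its $q$ largest singular values. Extend $s\mapsto\log\varphi^s(L)$ affinely between consecutive integers, and put $\varphi^s(L)=|\det L|^{s/d}$ for $s>d$. Then $\dimS K$ is the zero of the strictly decreasing function
\[
\cP(s)=\lim_{t\to\infty}\frac1t\log\sum_{|w|=t}\ \sup_{\omega\in[w]}\varphi^s\big(Df_w(\pi\sigma^t\omega)\big).
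\]
\end{definition}

Since $\varphi^s$ is submultiplicative, the limit is an infimum. Hence $\dimS$ is upper semicontinuous in the $C^1$ topology. Feng and Simon \cite[Theorem 1.1]{FS} proved that $\dimUB K\le\dimS K$ for every $C^1$ family.

\begin{remark}\label{rem:less}
Smooth regular Cantor sets have $\dimS K<d$. Indeed, for small $\delta$ the sets $f_w\big(B_\delta(K_a)\setminus B_{\mu\delta}(K_a)\big)$, with $wa$ admissible, are pairwise disjoint and lie in a bounded region. By bounded distortion of the Jacobian, the sums defining $\cP(d)$ tend to zero, so $\cP(d)<0$. Thus Theorem \ref{thm:A} applies, after smoothing, to every pair with $\dimS K<1$ and to every pair on the line.
\end{remark}

\begin{definition}[Random translations of level $\ell$]\label{def:trans}
Let $\ell$ be large and put $\rho=\nu^{2\ell}$. For $|v|=\ell$ choose a smooth function $\chi_v$ which equals $1$ on $B_\rho(K_v)$, vanishes outside $B_{3\rho}(K_v)$, and has $\|D^j\chi_v\|\le C\rho^{-j}$ for $j\le2$. Put
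\[
T_\tau=\id+\sum_{|v|=\ell}\chi_v\tau_v ,
\]
where the vectors $\tau_v$ are independent and uniformly distributed in $B_{\rho^3}$.
\end{definition}

By \eqref{eq:holder} the $\chi_v$ have disjoint supports, so $\|T_\tau-\id\|_{C^2}\le C\rho$.

\section{Sparse sets and monotone maps}\label{sec:mono}

This section contains two lemmas of Euclidean geometry. They involve no dynamics.

\begin{definition}[Sparse sets]
Let $1\le q\le d$ be an integer and $0<\lambda<1$. A set $Y\subset\R^d$ is \emph{$(q,\lambda,c)$-sparse} if
\[
\cN\big(P(Y\cap B),\lambda\big)\le c\lambda^{-q}
\]
for every ball $B$ of radius $1$ and every linear $P:\R^d\to\R^q$ with $\|P\|\le1$.
\end{definition}

The bound then holds with $C(R,d)c$ in place of $c$ for balls of radius $R$ and for $\|P\|\le R$. Moreover, $B_\lambda(Y)$ is $(q,\lambda,Cc)$-sparse, and its measure in any unit ball is at most $Cc$. The constants $c$ add under finite unions.

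\begin{definition}[Monotone maps]
A smooth map $h:\R^d\to\R^d$ is \emph{$L$-monotone} if $h-\id$ is bounded and every $Dh(x)$ is self-adjoint with spectrum in $[L^{-1},L]$.
\end{definition}

Both notions refer to a Euclidean norm, and we will use them for norms other than the standard one.

\subsection{Separating sparse sets}
The next lemma is a form of the classical retraction of the complement of a skeleton onto the dual skeleton. We use a weighted Voronoi decomposition, because its duality is given by the gradient of a convex function.

\begin{lemma}[Separation]\label{lem:sep}
There are $c,\lambda_0,C>0$, depending only on $d$, with the following property. Let $0\le k<d$ and $\lambda<\lambda_0$. If $Y$ is $(k+1,\lambda,c)$-sparse and $E$ is $(d-k,\lambda,c)$-sparse, then there is a $\lambda^{-3}$-monotone map $h$ such that
\[
|h-\id|\le C,\qquad \dist(h(Y),E)\ge\lambda/2 .
\]
\end{lemma}

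\begin{proof}
For $z\in\Z^d$ we will choose $p_z\in z+[0,1]^d$ and $t_z\in[0,1]$. Put
\[
e_z(x)=\tfrac12|x-p_z|^2+t_z,\qquad e(x)=\min_z e_z(x)\le d/2+1 .
\]
There is $R=R(d)$ such that $e_z(x)\le e(x)+1$ implies $|x-z|<R$. We want to avoid the following events, where $z_0,z_1,\dots$ are distinct lattice points at mutual distance at most $2R$.
\begin{itemize}
\item[(a)] The convex hull of $p_{z_0},\dots,p_{z_j}$, where $j\le k$, is at distance less than $\lambda$ from $E$.
\item[(b)] Some $x\in Y\cap B_R(z_0)$ has $|e_{z_i}(x)-e_{z_0}(x)|<\lambda$ for $i=1,\dots,k+1$.
\end{itemize}

First choose the $p_z$ independently and uniformly. In (a), fix the differences $p_{z_i}-p_{z_0}$, and let $P$ be an orthogonal projection of rank $d-k$ which kills them. The event forces $Pp_{z_0}$ to lie within $\lambda$ of $P(E\cap B_{C}(z_0))$. By sparseness and Fubini's theorem its probability is at most $Cc$.

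Each event shares variables with boundedly many others. The Lov\'asz local lemma \cite{EL} says that finitely many events of probability at most $1/(4\Delta)$, each sharing variables with at most $\Delta$ others, can be avoided simultaneously. So for small $c$ any finite family of events (a) can be avoided. These events are open in a compact product of cubes, so all of them can be avoided. Fix such $p_z$.

Now choose the $t_z$ independently and uniformly. The vector $(e_{z_i}(x)-e_{z_0}(x))_{i=1}^{k+1}$ is the sum of $(t_{z_i}-t_{z_0})_i$ and an affine function of $x$ whose linear part has norm at most $C$. By the sparseness of $Y$, each event (b) has probability at most $Cc$. As before, we can avoid all of them.

For $x\in Y$, the set $Z(x)=\{z:e_z(x)<e(x)+\lambda\}$ now has at most $k+1$ elements, by (b). By (a), the convex hull of $\{p_z:z\in Z(x)\}$ is at distance at least $\lambda$ from $E$. Define on $\R^d$
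\[
w_z(x)=\frac{\exp(-\lambda^{-2}e_z(x))}{\sum_{z'}\exp(-\lambda^{-2}e_{z'}(x))},
\qquad h_0(x)=\sum_zw_z(x)p_z .
\]
Since $w_z\le\exp(e-e_z)$, we have $\sum_z w_z(x)|p_z-x|^2\le C$. Thus $|h_0-\id|\le C$, and
\[
Dh_0=\lambda^{-2}\sum_zw_z\,(p_z-h_0)\otimes(p_z-h_0)
\]
is symmetric with spectrum in $[0,C\lambda^{-2}]$. For $z\notin Z(x)$ we have the better bound $w_z\le C\exp(-1/\lambda)\exp(e-e_z)$. So for $x\in Y$ the point $h_0(x)$ lies within $C\exp(-1/\lambda)$ of the convex hull above. The map $h=(1-\lambda^2)h_0+\lambda^2\id$ has the required properties.
\end{proof}

\subsection{Factorization along a sequence of norms}
The following lemma is the key to the non-conformal case. It makes no assumption on how the given norms are related. The interpolation in its proof is a matrix version of Minty's parametrization of monotone graphs \cite{Mi}. We write $\|\cdot\|_j$ for the operator norm associated with a norm $|\cdot|_j$.

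\begin{lemma}[Factorization]\label{lem:fac}
Let $|v|_j^2=\langle Q_j^{-1}v,v\rangle$, $j=1,\dots,N$, be Euclidean norms on $\R^d$. Let $L\ge2$ and suppose that
\[
\epsilon:=\frac{8d\log(1+L)}{N}\le 1 .
\]
Then there is a convex combination $W$ of the $Q_j$ such that the norm $|v|_*^2=\langle W^{-1}v,v\rangle$ has the following property. Every map $h$ which is $L$-monotone for $|\cdot|_*$ is a composition $h_N\circ\dots\circ h_1$ of smooth diffeomorphisms with
\[
\|Dh_j-\id\|_j\le\epsilon,\qquad \sup|h_j-\id|_*\le\sup|h-\id|_* .
\]
\end{lemma}

\begin{proof}
\emph{Choice of the norm.} For $c$ in the standard simplex of $\R^N$ put
\[
R_j=c_jQ_j,\quad W=\sum_jR_j,\quad
U_j=\frac WL+\sum_{i\le j}R_i,\quad V_j=\frac WL+\sum_{i\ge j}R_i,
\]
and $\kappa_j(c)=\tr\big(R_j(U_j^{-1}+V_j^{-1})\big)$. By concavity of $\log\det$,
\[
\tr(R_jU_j^{-1})\le\log\frac{\det U_j}{\det U_{j-1}},\qquad
\tr(R_jV_j^{-1})\le\log\frac{\det V_j}{\det V_{j+1}} .
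\]
Summing gives $\sum_j\kappa_j\le2d\log(1+L)$.

The function $\kappa_j$ is continuous and non-negative, and it vanishes exactly when $c_j=0$. So $c\mapsto(\kappa_j/\sum_i\kappa_i)_j$ is a continuous self-map of the simplex which sends each face into itself. Such a map is onto, by Brouwer's theorem. Choose $c$ whose image is the barycenter. Then all $c_j$ are positive and $\kappa_j\le\epsilon/4$ for all $j$.

Change coordinates linearly so that $W=\id$. Put
\[
S_j=R_1+\dots+R_j,\qquad G_j=S_j(\id-S_j)+L^{-1}\id\le\id .
\]
Since $R_j\le\kappa_jU_j$, we have $U_{j-1}\ge U_j/2$. For $s\in[0,1]$,
\[
\frac1{s(1-s)+L^{-1}}\le\frac1{s+L^{-1}}+\frac1{1-s+L^{-1}} .
\]
Applying this to $S_{j-1}$ gives $G_{j-1}^{-1}\le U_{j-1}^{-1}+V_j^{-1}$. Hence $\tr(R_jG_{j-1}^{-1})\le2\kappa_j$, and so
\begin{equation}\label{eq:RG}
R_j\le\tfrac\epsilon2\,G_{j-1}.
\end{equation}

\emph{The factors.} Let $H_j=\id+S_j(h-\id)$, so that $H_0=\id$ and $H_N=h$. Fix $j$, a point $x$ and a vector $\xi$. Write $S=S_j$, $G=G_j$ and
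\[
w=(Dh(x)-\id)\xi,\qquad \zeta=DH_j(x)\xi=\xi+Sw .
\]
For $t\in[L^{-1},L]$ we have $(t-1)^2\le Lt$. Therefore
\begin{align*}
L^{-1}|w|^2\le\langle\xi,Dh(x)\xi\rangle
&=\langle\zeta-Sw,\ \zeta+(\id-S)w\rangle\\
&=|\zeta|^2+\langle(\id-2S)\zeta,w\rangle-\langle S(\id-S)w,w\rangle .
\end{align*}
Put $a=|G^{1/2}w|$ and $b=|G^{-1/2}\zeta|$. The matrix $\id-2S$ commutes with $G$ and has norm at most $1$, and $G\le\id$. So the last inequality gives $a^2\le b^2+ab$, whence
\begin{equation}\label{eq:ab}
|G^{1/2}w|\le2|G^{-1/2}\zeta| .
\end{equation}
In particular $\zeta=0$ implies $w=0$ and $\xi=0$. Thus $H_j$ is a local diffeomorphism. It is at bounded distance from the identity, hence proper, hence a diffeomorphism of $\R^d$.

Define
\[
h_j=H_j\circ H_{j-1}^{-1}=\id+R_j(h-\id)\circ H_{j-1}^{-1}.
\]
The bound on the displacement follows from $R_j\le\id$. With $w,\zeta$ defined for the index $j-1$, the matrix $Dh_j-\id$ at $H_{j-1}(x)$ sends $\zeta$ to $R_jw$. By \eqref{eq:RG} and \eqref{eq:ab},
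\[
|R_j^{-1/2}R_jw|\le\sqrt{\epsilon/2}\,|G_{j-1}^{1/2}w|
\le2\sqrt{\epsilon/2}\,|G_{j-1}^{-1/2}\zeta|\le\epsilon\,|R_j^{-1/2}\zeta| .
\]
The norm $|R_j^{-1/2}\,\cdot\,|$ is proportional to $|\cdot|_j$, so this proves the lemma.
\end{proof}

The conclusion does not change if $|\cdot|_*$ is multiplied by a positive constant.

\section{Proof of the main theorems}\label{sec:main}

We use two propositions whose proofs are postponed to \S\ref{sec:random}.

\begin{proposition}\label{prop:sparse}
Let $K$ be a smooth regular Cantor set with $\dimS K<q$, where $q\in\{1,\dots,d\}$. There is $\gamma>0$ such that for every $\theta\in(0,1)$ there are smooth regular Cantor sets $K^n$, converging to $K$ in the $C^2$ topology, with the following property for all large $n$. If $\Gamma:\R^d\to\R^d$ is affine, not necessarily invertible, and $\|D\Gamma\|\le e^n$, then $\Gamma(K^n)$ is $(q,\lambda,\lambda^\gamma)$-sparse for all $\lambda\in[e^{-n},e^{-\theta n}]$.
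\end{proposition}

The second proposition serves only to state Theorem \ref{thm:B} in terms of box dimension. Stronger results are known for typical affine sets \cite{F1,So} and for generic repellers on surfaces \cite{LPTX}.

\begin{proposition}\label{prop:box}
A $C^1$-generic regular Cantor set has $\dimUB K=\dimS K$.
\end{proposition}

\subsection{Avoiding an affine subspace}
Both main theorems rest on the following statement.

\begin{theorem}\label{thm:avoid}
Let $K,K'\subset\R^d$ be regular Cantor sets and let $V\subset\R^d$ be an affine subspace with
\[
\fl{\dimS K}+\fl{\dimS K'}+\dim V<d .
\]
Then there are pairs $(\tilde K,\tilde K')$ arbitrarily $C^1$-close to $(K,K')$ such that $\tilde K-\tilde K'$ is disjoint from $V$.
\end{theorem}

\begin{proof}
Put $k=\fl{\dimS K}$ and $k'=\fl{\dimS K'}$. By upper semicontinuity we may replace the sets by smooth ones with $\dimS K<k+1$ and $\dimS K'<k'+1$. Let $\gamma$ be given by Proposition \ref{prop:sparse} for both. All symbolic notation below refers to $K$.

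Fix a small $\varepsilon>0$. Choose $\alpha>0$, an integer $M$ and $\zeta\in(0,1)$ such that
\[
\nu^{10\alpha}=e^{-1/2},\qquad A\mu^{\gamma M/4}<1,\qquad \mu^{1-\zeta}<\nu^\zeta .
\]
Next choose $\beta>0$ small in terms of these constants, and then $\theta>0$ small in terms of $\beta$ and $\varepsilon$. The requirements on $\beta$ and $\theta$ are stated where they are used. Finally let $n\to\infty$, and set
\begin{gather*}
D=\fl{\alpha n},\qquad N=\fl{\beta n},\qquad N'=\fl{\zeta N},\qquad H=MN,\\
\lambda=e^{-\theta n},\qquad r_1=\mu^{D/2},\qquad r=e^{-n/2}\le\nu^{10D}.
\end{gather*}
We assume that $\beta$ is so small that $H<D$.

\medskip\noindent
\textbf{Step 1. Sparseness.}
Replace $K,K'$ by the $n$-th terms of the sequences given by Proposition \ref{prop:sparse}, and keep the same notation. The constants $\mu,\nu,\delta_0$ and the $C^2$ bounds are uniform in $n$. Put $E=K'+V$. We have to move $K$ off $E$.

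For affine $\Gamma$ with $\|D\Gamma\|\le e^n$ and for $\delta\in[e^{-n},\lambda]$, we claim that
\begin{equation}\label{eq:sp}
\Gamma(K)\text{ is }(k+1,\delta,\delta^\gamma)\text{-sparse},\qquad
\Gamma(E)\text{ is }(d-k,\delta,C\delta^\gamma)\text{-sparse}.
\end{equation}
Only the second assertion needs proof. Write $\Gamma(E)=\Gamma(K'+v)+V_1$, where $v\in V$ and $V_1$ is a linear subspace of dimension at most $\dim V$. Let $P:\R^d\to\R^{d-k}$ have norm at most $1$. Since $k'+1+\dim V\le d-k$, there is an orthogonal projection $P'$ of $\R^{d-k}$, of rank $k'+1$, which kills $P(V_1)$. Let $\Pi$ be the orthogonal projection onto $V_1^\perp$. Given $x\in\R^d$, put $\Gamma'=\Pi(\Gamma(\cdot+v)-x)$. Then
\[
P'P\big(\Gamma(E)\cap B_1(x)\big)\subset P'Px+P'P\big(\Gamma'(K')\cap B_1\big).
\]
The right side has covering number at most $\delta^{\gamma-k'-1}$ at scale $\delta$. The kernel of $P'$ contributes a factor $C\delta^{-(d-k-k'-1)}$, which proves \eqref{eq:sp}.

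In particular, for a fixed ball $B$ containing $B_1(K)$,
\begin{equation}\label{eq:vol}
|B_\delta(E)\cap B|\le C\delta^\gamma\qquad(e^{-n}\le\delta\le\lambda).
\end{equation}

\medskip\noindent
\textbf{Step 2. Bounded multiplicity.}
This step is a quantitative version of \cite[Lemma 2]{Mo}. Given a diffeomorphism $T$, let $X\subset\Sigma$ be the union of the $D$-cylinders $[w]$ for which $T(K_w)$ meets $B_{r_1}(E)$. We find $T$ with $\|T-\id\|_{C^2}=o(1)$ such that
\begin{equation}\label{eq:mult}
\#\{u:\ 0\le|u|\le2H,\ uz\in X\}\le M\qquad\text{for every }z\in\Sigma .
\end{equation}
For any $T$ this close to the identity, $\omega\in X$ implies $\dist(T\pi\omega,E)<2r_1$.

Let $\Sigma_0$ consist of the sequences with $\sigma^i\omega=\sigma^j\omega$ for some $0\le i<j\le2H$. It has at most $A^{4H}$ elements. Fix an integer $C_1>2$ with $A^4\mu^{\gamma C_1/2}<1$, and put $\ell=C_1H$ and $r_0=\mu^{\ell/2}$. For small $\beta$ we have $\ell\le D/2$. For small $\theta$, both $r_0$ and $2r_1$ lie in the range of \eqref{eq:vol}. Since $A^{4H}r_0^\gamma\to0$, there is a vector $t=o(1)$ such that
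\[
\dist(\pi\omega+t,E)\ge r_0\qquad(\omega\in\Sigma_0).
\]
Let $T=T_\tau+t$, where $T_\tau$ is the random translation of level $\ell$. Since $r_0-C\mu^\ell>2r_1$, an $\ell$-cylinder which meets $\Sigma_0$ does not meet $X$.

Suppose that $u\ne u'$ have length at most $2H$ and that $uz,u'z\in X$. Then $uz$ and $u'z$ lie in different $\ell$-cylinders. This is clear if $|u|=|u'|$. If $|u|<|u'|$, a common prefix of length $\ell$ would have period $|u'|-|u|$ from position $|u|$ on. It would then be a prefix of an element of $\Sigma_0$, which is impossible.

On $K_v$ we have $T(x)=x+\tau_v+t$. By \eqref{eq:vol} and independence, $M+1$ given sequences in different $\ell$-cylinders all belong to $X$ with probability at most $(C\rho^{-3d}r_1^\gamma)^{M+1}$. It suffices to test \eqref{eq:mult} on one $z$ in each $D$-cylinder. So \eqref{eq:mult} fails with probability at most
\[
A^D\big(CA^{2H+1}\rho^{-3d}r_1^\gamma\big)^{M+1}\le A^D\mu^{\gamma DM/4}<1 ,
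\]
provided that $\beta$ is so small that $CA^{2H+1}\rho^{-3d}\le r_1^{-\gamma/2}$. Fix $T$ satisfying \eqref{eq:mult}.

\medskip\noindent
\textbf{Step 3. Disjoint orbit segments.}
Let $\cR=\bigcup_{t=0}^H\sigma^tX$. Let $\cJ$ be the union of $X$ and the set of points which have at least two $\sigma$-preimages in $\cR$. Define
\[
\cC=\{z\in\cR\cap\cJ:\ \sigma^jz\in\cR\setminus\cJ\text{ for }1\le j\le N\}.
\]
Since $H<D$, the sets $\cR$ and $\cJ$ are unions of $D$-cylinders, and $\cC$ is a union of $(D+N)$-cylinders. We claim the following.
\begin{itemize}
\item[(i)] If $z,z'\in\cC$ and $\sigma^iz=\sigma^jz'$ with $0\le i\le j\le N$, then $i=j$ and $z=z'$.
\item[(ii)] Each $\omega\in X$ enters $\cC$ for the first time at some $t\le H$. For $s<t$, the point $\sigma^s\omega$ is not in $\bigcup_{j=0}^N\sigma^j\cC$.
\end{itemize}

If $i\ge1$ in (i), the common point has only one preimage in $\cR$, so $\sigma^{i-1}z=\sigma^{j-1}z'$. Repeating this gives $z=\sigma^{j-i}z'$. Since $z\in\cJ$, we get $j=i$ and $z=z'$.

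For (ii), consider the times $t\in[0,H]$ with $\sigma^t\omega\in\cJ$. To each we attach a word $u$ counted in \eqref{eq:mult} for $z=\sigma^H\omega$. If $\sigma^t\omega\in X$, take $u=\omega_t\dots\omega_{H-1}$. Otherwise $t\ge1$, and $\sigma^t\omega$ has a preimage $\sigma^s\omega'\ne\sigma^{t-1}\omega$ with $\omega'\in X$ and $s\le H$. Then take $u=\omega'_0\dots\omega'_s\omega_t\dots\omega_{H-1}$. In both cases the longest common suffix of $u$ and $\omega|H$ has length exactly $H-t$. So the words are distinct, and there are at most $M$ such times.

One of these times is $0$, and $H=MN$. Hence one of them is at most $(M-1)N$ and is followed by $N$ times outside $\cJ$. At that time $\omega$ is in $\cC$. Let $t$ be the first entry time, and suppose that $\sigma^s\omega=\sigma^jz$ with $s<t$, $z\in\cC$ and $j\le N$. If $j\ge1$, this point is not in $\cJ$, so $s\ge1$ and $\sigma^{s-1}\omega=\sigma^{j-1}z$. Repeating gives $\sigma^{s-j}\omega\in\cC$, a contradiction. This proves (ii).

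Let $c$ range over the words of length $D+N$ with $[c]\subset\cC$, and put $K_{c,j}=\pi(\sigma^j[c])$ for $0\le j\le N$. By (i), the sets $\sigma^j[c]$ are pairwise disjoint cylinders, of lengths between $D$ and $2D$. By \eqref{eq:holder},
\begin{equation}\label{eq:isol}
\operatorname{diam}K_{c,j}\le C\mu^D,\qquad
\dist(K_{c,j},K\setminus K_{c,j})\ge\delta_0\nu^{2D}.
\end{equation}

\medskip\noindent
\textbf{Step 4. The deformation along one segment.}
Fix $c$, put $Y=K_{c,N'}$, and choose $y_0\in Y$. For $0\le j<N'$ let
\[
\Phi_j=f_{c_j}\circ\dots\circ f_{c_{N'-1}},\qquad |v|_j=|D\Phi_j(y_0)v| .
\]
Then $\Phi_j(Y)=K_{c,j}$ and $\nu^{N'}|v|\le|v|_j\le|v|$. Put $L=\lambda^{-3}$, and take $\theta$ so small that
\begin{equation}\label{eq:theta}
\frac{8d\log(1+L)}{N'}\le\varepsilon,\qquad
L\mu^{N-N'}\nu^{-N'}=o(\lambda),\qquad r\nu^{-3H}=o(\lambda).
\end{equation}
The second condition can be met by the choice of $\zeta$, and the third because $r\nu^{-3H}\le\nu^{7D}$. Apply Lemma \ref{lem:fac} to the norms $|\cdot|_j$, listed in reverse order. As $W$ is a convex combination of the $Q_j$, we can rescale the resulting norm so that
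\begin{equation}\label{eq:star}
r^{-1}|v|\le|v|_*\le r^{-1}\nu^{-N'}|v| .
\end{equation}

By \eqref{eq:mult}, there are at most $M$ words $u$ with $|u|\le H$ such that $uc$ is admissible and $[uc]\subset X$. For these words put
\[
\Psi_u=T\circ f_u\circ\Phi_0,\qquad E_c=\bigcup_u\Psi_u^{-1}(E).
\]
The maps $\Psi_u$ have bounded second derivatives, and $\|(D\Psi_u)^{-1}\|\le2\nu^{-2H}$. On a unit ball for $|\cdot|_*$, the map $\Psi_u$ differs by at most $Cr^2$ from its affine part $\bar\Psi$ at the center. So the part of $\Psi_u^{-1}(E)$ in this ball is within $*$-distance $Cr\nu^{-3H}<\lambda$ of $\bar\Psi^{-1}(E)$. From the standard norm to $|\cdot|_*$, the linear part of $\bar\Psi^{-1}$ has norm at most $2r^{-1}\nu^{-3H}\le e^n$.

By \eqref{eq:sp} it follows that, for the norm $|\cdot|_*$, the set $E_c$ is $(d-k,\lambda,CM\lambda^\gamma)$-sparse and $Y$ is $(k+1,\lambda,\lambda^\gamma)$-sparse. For large $n$, Lemmas \ref{lem:sep} and \ref{lem:fac} give a map $h=h_0\circ\dots\circ h_{N'-1}$, which is $L$-monotone for $|\cdot|_*$, such that
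\begin{equation}\label{eq:h}
\dist_*(h(Y),E_c)\ge\lambda/2,\qquad |h_j-\id|\le Cr,\qquad \|Dh_j-\id\|_j\le\varepsilon .
\end{equation}

Put $g_{c,j}=\Phi_j\circ h_j\circ\Phi_j^{-1}$ and $r_2=\nu^{5D}$. Then $|g_{c,j}-\id|\le Cr$. If $\Phi_j(x)\in B_{3r_2}(K_{c,j})$, both $x$ and $h_j(x)$ are within $C\mu^D$ of $y_0$. At such points
\[
D\Phi_j=\big(\id+O(\mu^D\nu^{-N})\big)D\Phi_j(y_0),
\]
and $\mu^D\nu^{-N}\to0$ for small $\beta$. By the definition of $|\cdot|_j$, we conclude that in the standard norm
\begin{equation}\label{eq:small}
\|Dg_{c,j}-\id\|\le\varepsilon+o(1)\qquad\text{on }B_{3r_2}(K_{c,j}).
\end{equation}
All these estimates are uniform in $c$ and $j$.

\medskip\noindent
\textbf{Step 5. The perturbed Cantor set.}
Choose smooth functions $\chi_{c,j}$ with values in $[0,1]$, equal to $1$ on $B_{r_2}(K_{c,j})$, supported in $B_{3r_2}(K_{c,j})$, and with gradient at most $C/r_2$. By \eqref{eq:isol} their supports are disjoint. Put
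\[
\Theta=\id+\sum_c\sum_{j<N'}\chi_{c,j}\,(g_{c,j}-\id),\qquad \tilde f_a=\Theta\circ f_a .
\]
Since $r/r_2\to0$, \eqref{eq:small} gives $\|\Theta-\id\|_{C^1}\le2\varepsilon$ for large $n$. Also $|\Theta-\id|\le Cr$, so the coding $\tilde\pi$ of $(\tilde f_a)$ satisfies $|\tilde\pi-\pi|\le Cr$. The point $f_{\omega_0}(\tilde\pi\sigma\omega)$ is therefore within $Cr<r_2$ of $\pi\omega$. By \eqref{eq:isol},
\begin{equation}\label{eq:rec}
\tilde\pi\omega=
\begin{cases}
g_{c,j}\big(f_{\omega_0}(\tilde\pi\sigma\omega)\big)&\text{if }\omega\in\sigma^j[c]\text{ with }j<N',\\
f_{\omega_0}(\tilde\pi\sigma\omega)&\text{otherwise.}
\end{cases}
\end{equation}

We show that $T\tilde\pi\omega\notin E$ for every $\omega$. If $\omega\notin X$, this follows from $\dist(T\pi\omega,E)\ge r_1$ and $r=o(r_1)$.

If $\omega\in X$, write $\omega=uz$, where $|u|$ is the first entry time into $\cC$ and $z\in[c]$. Put $y=\tilde\pi\sigma^{N'}z$. By (ii) and \eqref{eq:rec}, $\tilde\pi\omega=f_u(\tilde\pi z)$. Over the next $N'$ steps the conjugations cancel, and $\tilde\pi z=\Phi_0(h(y))$. Thus
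\[
T\tilde\pi\omega=\Psi_u(h(y)).
\]
By (i), the second case of \eqref{eq:rec} applies to $\sigma^jz$ for $N'\le j<N$. Hence $y$ is within $C\mu^{N-N'}r$ of $\pi\sigma^{N'}z\in Y$. By \eqref{eq:star} and \eqref{eq:theta},
\[
\dist_*(h(y),h(Y))\le CL\mu^{N-N'}\nu^{-N'}=o(\lambda).
\]
So $h(y)\notin E_c$ by \eqref{eq:h}, which gives $T\tilde\pi\omega\notin E$.

The regular Cantor set $T\tilde\pi(\Sigma)$ is therefore disjoint from $K'+V$. It is generated by the maps $T\circ\tilde f_a\circ T^{-1}$, whose $C^1$ distance from the smooth generators we started with is at most $2\varepsilon+o(1)$. Since $\varepsilon$ was arbitrary, the theorem is proved.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
The first assertion is Theorem \ref{thm:avoid} with $V=\{0\}$. For the second we cross two blenders, following the idea of \cite{As}. The hypotheses force $1\le k\le d-1$. Write $z=(x,y)\in\R^k\times\R^{d-k}$, use maximum norms, and put $Q=[-1,1]^d$.

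\medskip\noindent
\textbf{Step 1. The sets.}
Let $u_1,\dots,u_I$ be $\frac1{100}$-dense in $[-\frac12,\frac12]^k$, and let $v_1,\dots,v_I\in\R^{d-k}$ be distinct, with $|v_i|\le\frac1{100}$. Put
\[
f_i(x,y)=(x/4+u_i,\ by+v_i),
\]
where $0<b<\frac1{100}$ is so small that the $f_i(Q)$ are disjoint and $I4^{-k}b^{p-k}<1$. Choose an integer $J$ with $J^d(8J)^{-p}>1$, and then $0<t<1/(8J)$ such that
\[
I4^{-k}b^{p-k}+J^dt^p=1 .
\]
Add $J^d$ homotheties of ratio $t$ which map $Q$ to disjoint cubes in $[\frac12,1]^d$. With the full shift, these maps generate an affine Cantor set $K$. The function $\varphi^p$ is multiplicative on their linear parts, so $\dimS K=p$. Define $K'$ in the same way, with $q$ in place of $p$ and the roles of $x$ and $y$ exchanged.

\medskip\noindent
\textbf{Step 2. Stability.}
Consider perturbations $\tilde f_i=f_i+(e_i^1,e_i^2)$ and $\tilde f'_i$ whose error terms have supremum and Lipschitz constant at most $10^{-3}$. Given words $w_1\dots w_n$ and $w'_1\dots w'_n$ in these letters, we look for points $z_j=(x_j,y_j)$ and $z'_j=(x_j',y_j')$ with
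\[
z_0=z_0',\qquad z_{j-1}=\tilde f_{w_j}(z_j),\qquad z'_{j-1}=\tilde f'_{w'_j}(z'_j)\qquad(1\le j\le n),
\]
where the \emph{data} $y_n,x_n'$ are prescribed. Write the equations as
\[
x_j=4\big(x_{j-1}-u_{w_j}-e^1_{w_j}(z_j)\big),\qquad
y_{j-1}=by_j+v_{w_j}+e^2_{w_j}(z_j),
\]
and symmetrically for $y'_j$ and $x'_{j-1}$. In the norm $\max_j10^{n-j}\max(|z_j|,|z_j'|)$, the right sides are $\frac12$-Lipschitz in the unknowns and the data together. So there is a unique solution, and changing the data by at most $\delta$ changes $x_n$ and $y_n'$ by at most $\delta$.

We choose the letters inductively so that the solution with zero data has $|x_n|,|y_n'|\le\frac12$. This holds for $n=0$. Given it for $n$, choose $u_{w_{n+1}}$ within $\frac1{100}$ of $x_n$, and choose $w'_{n+1}$ symmetrically. The solution of length $n+1$ with zero data restricts to a solution of length $n$ with data of size at most $\frac1{50}$. Hence
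\[
|x_{n+1}|,\ |y'_{n+1}|\le4\big(\tfrac1{50}+\tfrac1{100}+10^{-3}\big)<\tfrac12 .
\]
For each $n$ we thus have $z_n,z_n'\in Q$, so $z_0$ is within $C2^{-n}$ of both perturbed Cantor sets. They therefore intersect.

Finally, all linear parts have norm less than $\frac12$. By the theorem of Falconer and Solomyak \cite{F1,So}, for almost all translation parts the Hausdorff and box dimensions equal the affinity dimension. A small change of the translations completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:B}}
Fix $j<d$. The pairs with $\fl{\dimS K}+\fl{\dimS K'}\le j$ form an open set. Consider the countably many affine subspaces $V$ obtained by giving rational values to $j+1$ of the coordinates. They have dimension $d-j-1$. For each of them, the condition $(K-K')\cap V=\emptyset$ is open, and by Theorem \ref{thm:avoid} it is dense in this open set.

So for a generic pair in this set, each point of $K-K'$ has at most $j$ rational coordinates. The set of such points has topological dimension $j$ \cite{HW}. It has empty interior and does not contain $0$. Since $K-K'$ is compact, this proves the theorem with $\dimS$ in place of $\dimUB$, the case $j\ge d$ being trivial. Proposition \ref{prop:box} finishes the proof. \qed

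\section{Random translations of cylinders}\label{sec:random}

It remains to prove Propositions \ref{prop:sparse} and \ref{prop:box}. Random translations are a standard tool in dimension theory \cite{F1,JPS} and in the study of stable intersections \cite{MY}. Here the same translation may occur many times along an orbit, and bounded distortion is not available. We handle the first difficulty by waiting for a block which has not been used before. For the second we follow Yomdin and replace smooth maps by Taylor polynomials.

\subsection*{Semialgebraic facts}
We use the following standard facts on semialgebraic sets and maps of bounded complexity, that is, described by boundedly many polynomials of bounded degree. The constants depend only on the complexity and the dimensions, and not on the coefficients. See \cite{vdD} and \cite[Chapters 4--5]{YC}.
\begin{itemize}
\item[(S1)] A projection of such a set has bounded complexity, and the projection map has a semialgebraic section of bounded complexity.
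\item[(S2)] If $S\subset B_3\subset\R^q$ and $\delta\le1$, then $|B_\delta(S)|\le|S|+C\delta$. This is the tube estimate for $\partial S$, which has dimension less than $q$.
\item[(S3)] Let $S$ lie in a unit ball of $\R^d$, and let $\xi$ map $S$ into a unit ball of $\R^d$. Then $\xi$ is $C^1$ on an open set of full measure in $S$, and its graph has $d$-dimensional volume at most $C$. In particular $\int_S\varphi^q(D\xi)\le C$ for $q=0,\dots,d$.
\end{itemize}

\subsection*{The random family}
Let $F$ be smooth. Fix a small $\eta>0$, put $\ell=\fl{\eta n}$, and let $T_\tau$ be the random translation of level $\ell$. The family $(T_\tau\circ f_a)$ converges to $F$ in $C^2$ as $n\to\infty$, uniformly in $\tau$. Denote its coding by $\pi_\tau$ and its Cantor set by $K^\tau$.

Call $w^{(j)}=w_j\dots w_{j+\ell-1}$ the \emph{block} of $w$ at position $j$. We have $|\pi_\tau-\pi|\le C\rho^3<\rho$, and hence
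\[
\pi_\tau\omega=f_{\omega_0}(\pi_\tau\sigma\omega)+\tau_{\omega^{(0)}} .
\]
Thus $\pi_\tau\sigma^i\omega=f^\tau_{\omega,i,j}(\pi_\tau\sigma^j\omega)$ for $i\le j$, where
\[
f^\tau_{w,i,j}=(f_{w_i}+\tau_{w^{(i)}})\circ\dots\circ(f_{w_{j-1}}+\tau_{w^{(j-1)}}).
\]
For $|v|=\ell$ fix a ball $B^v$ of radius $C\mu^\ell$, the same radius for all $v$, which contains $\pi_\tau[v]$ for every $\tau$. Then $f^\tau_{w,i,j}$ maps $B^{w^{(j)}}$ into the concentric triple of $B^{w^{(i)}}$.

As a function of the point and of any one parameter $\tau_v$, the map $f^\tau_{w,i,j}$ has derivatives of each order bounded independently of $w,i,j,n$. This again follows from the chain rule and $\mu<1$. The relevant domains have diameter $O(\mu^{\eta n})$. So, for any fixed $C_2$, Taylor polynomials \emph{of degree independent of $n$} approximate these maps within $e^{-C_2n}$ in $C^1$, also on the balls enlarged four times.

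\subsection*{Dictionaries}
Fix $p_0$ with $\sum_{j\ge p_0}\mu^j\le\frac14$. Let $n_*=\fl{C_3n}$, where the constant $C_3$ is so large that $\mu^{n_*}\le e^{-3n}$. A \emph{dictionary} is a set $\cD$ of at most $n^2$ words of length $\ell$ which contains all such words having a period less than $p_0$. The number of the latter is bounded.

Given $\cD$, let $t(\omega)$ be the least $t<n_*$ with $\omega^{(t)}\notin\cD$, and put $t(\omega)=n_*$ if there is none. Then:
\begin{itemize}
\item[(D1)] The prefix $\omega|t(\omega)$ takes at most $e^{o(n)}$ values.
\item[(D2)] Let $t=t(\omega)<n_*$ and $v=\omega^{(t)}$. The map $f^\tau_{\omega,0,t}$ does not depend on $\tau_v$. The derivatives with respect to $\tau_v$ of $f^\tau_{\omega,t,j}$, for $j>t$, and of $\pi_\tau\sigma^t\omega$ are within $\frac14$ of $\id$.
\end{itemize}
For (D1), the prefix is determined by its length $t$ and by the blocks at the positions $0,\ell,2\ell,\dots$ below $t$. These blocks are in $\cD$, and their number is bounded independently of $n$. For (D2), the block $v$ does not occur before position $t$. Its occurrence at $t$ contributes $\id$ to the derivative. A later occurrence at $t+i$ contributes a matrix of norm at most $\mu^i$, and $i\ge p_0$ because $v\notin\cD$.

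\subsection*{Proof of Proposition \ref{prop:sparse}}
For a word $w$ of length $b$ put
\[
\psi(w)=\sup\varphi^q\big(Df_{w_0}(x_1)\cdots Df_{w_{b-1}}(x_b)\big),
\]
the supremum being over $\omega\in[w]$ and points with $|x_j-\pi\sigma^j\omega|\le\delta_1$. Since $\cP(q)<0$, we have $\sum_{|w|=b}\psi(w)<1$ for some $b$ if $\delta_1>0$ is small. By submultiplicativity there is $\kappa>0$ such that
\begin{equation}\label{eq:psi}
\sum_{|w|=b}\psi(w)\le Ce^{-\kappa b}\qquad\text{for all }b .
\end{equation}
Define $\gamma$ by $5\gamma=\min\{\frac12,\frac{\kappa}{2\log A}\}$. Given $\theta$, choose $\eta$ so small that
\begin{equation}\label{eq:eta}
A^\ell\rho^{-3d}\le e^{\gamma\theta n/2}.
\end{equation}
Let $P:\R^d\to\R^q$ be the coordinate projection. For now, fix an affine map $\Gamma$ with $\|D\Gamma\|\le e^n$ and a number $\lambda\in[e^{-n},4e^{-\theta n}]$. We estimate the moments of the measure of
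\[
Z=B_\lambda\big(P(\Gamma(K^\tau)\cap B_2)\big).
\]

\medskip\noindent
\textbf{Step 1. One word.}
Let $b=\fl{\log(1/\lambda)/(2\log A)}$. For a dictionary $\cD$, let $\cW(\cD)$ be the set of words $w=\omega|(t+b+\ell)$ with $\omega\in\Sigma$ and $t=t(\omega)$. For such a word put $w'=w_t\dots w_{t+b-1}$, $B=B^{w^{(t+b)}}$, and
\[
Z(w)=B_\lambda\big(P(\Gamma f^\tau_{w,0,t+b}(B)\cap B_2)\big).
\]
This set depends only on the parameters indexed by blocks of $w$. For every $\cD$ we have $Z\subset\bigcup_{w\in\cW(\cD)}Z(w)$. Put
\[
\mathcal E(w)=C\rho^{-3d}\big(\psi(w')+\lambda\big).
\]
If $t=n_*$, then $Z(w)$ has diameter at most $3\lambda$, so $|Z(w)|\le\mathcal E(w)$ for all $\tau$. If $t<n_*$ and $v=w^{(t)}$, we claim that for all values of the other parameters
\begin{equation}\label{eq:one}
\mathbb E_{\tau_v}|Z(w)|\le\mathcal E(w).
\end{equation}

Write $u=\tau_v$. Let $O(z)$ and $G(u,\xi)$ be Taylor polynomials of $f^\tau_{w,0,t}(z)$ and $f^\tau_{w,t,t+b}(\xi)$ with $C^1$ error at most $e^{-3n}$. By (D2), $O$ does not depend on $u$, and on $B_{\rho^3}\times B$ we have
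\[
\|\partial_uG-\id\|\le\tfrac12,\qquad \varphi^q(\partial_\xi G)\le\psi(w')+\lambda .
\]
Put $p=P\circ\Gamma\circ O$ and
\[
S_u=\{p(G(u,\xi)):\ \xi\in B,\ |\Gamma O G(u,\xi)|<3\}.
\]
Then $Z(w)\subset B_{2\lambda}(S_u)$, so $|Z(w)|\le|S_u|+C\lambda$ by (S2).

Let $y$ be a regular value of $p$, and let $U_y=\{u\in B_{\rho^3}:y\in S_u\}$. By (S1) there is a semialgebraic map $\xi:U_y\to B$ of bounded complexity with $p(G(u,\xi(u)))=y$. We differentiate this identity at almost every $u\in U_y$. Since $Dp$ has rank $q$, the matrix $\partial_uG+\partial_\xi G\,D\xi$ has a kernel of dimension at least $q$. For $e$ in this kernel, $|\partial_\xi G\,D\xi\,e|=|\partial_uG\,e|\ge|e|/2$. Therefore
\[
2^{-q}\le\varphi^q(\partial_\xi G\,D\xi)\le(\psi(w')+\lambda)\,\varphi^q(D\xi).
\]
Integrating over $U_y$ and using (S3), we get $|U_y|\le C(\psi(w')+\lambda)$. By the theorems of Sard and Fubini,
\[
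\int|S_u|\,du=\int_{B_3}|U_y|\,dy\le C(\psi(w')+\lambda).
\]
Dividing by $|B_{\rho^3}|$ proves \eqref{eq:one}.

By (D1), \eqref{eq:psi} and \eqref{eq:eta}, for large $n$ and every dictionary,
\begin{equation}\label{eq:sum}
\sum_{w\in\cW(\cD)}\mathcal E(w)\le e^{o(n)}A^\ell\rho^{-3d}\big(e^{-\kappa b}+A^b\lambda\big)\le\lambda^{4\gamma}.
\end{equation}

\medskip\noindent
\textbf{Step 2. Moments.}
Fix an integer $m$. Consider the sequences $(w_1,\dots,w_m)$ with $w_i\in\cW(\cD_i)$, where $\cD_i$ consists of the words with a period less than $p_0$ and all blocks of $w_1,\dots,w_{i-1}$. Each $\cD_i$ has $O(mn)$ elements, so it is a dictionary for large $n$. Using the covering of $Z$ repeatedly gives
\[
|Z|^m\le\sum_{(w_1,\dots,w_m)}|Z(w_1)|\cdots|Z(w_m)| .
\]
The parameter integrated in \eqref{eq:one} for $w_i$ is indexed by a block outside $\cD_i$. It therefore does not affect $Z(w_1),\dots,Z(w_{i-1})$. Removing the factors in the order $i=m,\dots,1$, we see that the expectation of each product is at most $\mathcal E(w_1)\cdots\mathcal E(w_m)$. Summing in the same order and using \eqref{eq:sum}, we obtain $\mathbb E|Z|^m\le\lambda^{4\gamma m}$. Hence
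\begin{equation}\label{eq:tail}
\mathbb P\big(|Z|>\lambda^{3\gamma}\big)\le\lambda^{\gamma m}\le(4e^{-\theta n})^{\gamma m}.
\end{equation}

\medskip\noindent
\textbf{Step 3. All affine maps at once.}
If $\|D\Gamma\|\le e^n$ and $\Gamma(K^\tau)$ meets $B_1$, then $|\Gamma(0)|\le Ce^n$. The maps satisfying these two bounds have an $e^{-2n}$-dense subset with at most $e^{Cn}$ elements. There are $O(n)$ powers of $2$ in $[e^{-n},4e^{-\theta n}]$. If $m$ is large, \eqref{eq:tail} gives a parameter $\tau$ such that $|Z|\le\lambda^{3\gamma}$ for all these maps and all these values of $\lambda$. Let $K^n=K^\tau$.

Given any $\Gamma$ and $\lambda$ as in the proposition, use a nearby map from the finite set and a power of $2$ in $[2\lambda,4\lambda]$. This gives $|B_\lambda(P(\Gamma(K^n)\cap B_1))|\le(4\lambda)^{3\gamma}$, and hence for large $n$
\[
\cN\big(P(\Gamma(K^n)\cap B_1),\lambda\big)\le C\lambda^{3\gamma-q}\le\lambda^{\gamma-q}.
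\]
Every linear map $\R^d\to\R^q$ of norm at most $1$ is an orthogonal map, followed by $P$, followed by a map of norm at most $1$. Orthogonal maps and translations can be absorbed in $\Gamma$. So $\Gamma(K^n)$ is $(q,\lambda,\lambda^\gamma)$-sparse. \qed

\subsection*{Proof of Proposition \ref{prop:box}}
Let $F$ be smooth, let $0<s<\dimS K$, and put $r=e^{-n}$. We first show that, for every fixed $\eta$ and large $n$, some $\tau$ satisfies
\begin{equation}\label{eq:count}
\cN(K^\tau,r)\ge r^{-s}\rho^{3d}e^{-o(n)} .
\end{equation}

For an invariant measure $\mathfrak m$ on $\Sigma$, let $\mathfrak h$ be its entropy and put
\[
\Lambda_s=\lim_{t\to\infty}\frac1t\int\log\varphi^s\big(Df_{\omega|t}(\pi\sigma^t\omega)\big)\,d\mathfrak m(\omega).
\]
The subadditive variational principle \cite{CFH} says that $\cP(s)$ is the supremum of $\mathfrak h+\Lambda_s$. So there is an ergodic $\mathfrak m$ with $\mathfrak h+\Lambda_s>0$, and in particular $\mathfrak h>0$. Increase $C_3$ so that $e^{-\mathfrak hn_*}\le r^d$.

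There is a set $\Omega$ with $\mathfrak m(\Omega)\ge\frac12$ such that
\begin{equation}\label{eq:typ}
\mathfrak m[\omega|t]\le e^{-\mathfrak ht+o(n)},\qquad
\varphi^q\big(Df^\tau_{\omega,0,t}(z)\big)\ge e^{\Lambda_qt-o(n)},
\end{equation}
uniformly in $\omega\in\Omega$, $t\le n_*$, $q\in\{0,\dots,d\}$, $\tau$ and $z\in B^{\omega^{(t)}}$. The first bound follows from the theorems of Shannon--McMillan--Breiman and Egorov.

For the second, put $L_i=\bigwedge^qDf_{\omega_i}(\pi\sigma^{i+1}\omega)$. By Kingman's theorem, $\|L_0\cdots L_{t-1}\|=e^{\Lambda_qt+o(n)}$. For each fixed $l$, submultiplicativity gives
\[
\log\|L_i\cdots L_{j-1}\|\le\frac1l\sum_{i\le a<j}\log\|L_a\cdots L_{a+l-1}\|+O(l).
\]
Birkhoff's theorem, with $l$ arbitrarily large, then yields $\|L_i\cdots L_{j-1}\|\le e^{\Lambda_q(j-i)+o(n)}$ for $i\le j\le n_*$. Egorov's theorem makes these estimates uniform on a set $\Omega$. The factors of $\bigwedge^qDf^\tau_{\omega,0,t}(z)$ are $L_i+O(\mu^\ell)$. Expanding the product, we see that it differs from $L_0\cdots L_{t-1}$ by at most
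\[
\sum_{a\ge1}(Cn_*\mu^\ell)^ae^{\Lambda_qt+(a+1)o(n)}\le\mu^{\ell/2}e^{\Lambda_qt}.
\]
This proves \eqref{eq:typ}.

Fix $\omega\in\Omega$, and take the smallest dictionary containing its blocks at positions less than $n_*$. By (D1) and \eqref{eq:typ}, the set of $\omega'\in\Omega$ with $t(\omega')=t$ has measure at most $e^{-\mathfrak ht+o(n)}$. For such an $\omega'$ with $t<n_*$, let $v$ be its block at position $t$, and freeze all parameters except $\tau_v$. Then $\pi_\tau\omega$ stays within $r$ of a fixed point $x$. By (D2), the point $z=\pi_\tau\sigma^t\omega'\in B^v$ has probability density at most $C\rho^{-3d}$.

Let $O$ be a Taylor polynomial of $f^\tau_{\omega',0,t}$ with $C^1$ error at most $r\nu^{dn_*}$. It still satisfies the second bound in \eqref{eq:typ}. The event $|\pi_\tau\omega-\pi_\tau\omega'|\le r$ forces $z$ into the set $S=\{z\in B^v:|O(z)-x|<4r\}$. Applying (S3) to $(O-x)/(4r)$ on $S$ gives
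\[
\mathbb P\big(|\pi_\tau\omega-\pi_\tau\omega'|\le r\big)\le C\rho^{-3d}|S|\le\rho^{-3d}r^qe^{-\Lambda_qt+o(n)}\qquad(q=0,\dots,d).
\]
Since $\Lambda_s$ is affine between consecutive integers, the same bound on the probability holds with $s$ in place of $q$.

Now integrate over $\omega'$ and $\omega$, using $\mathfrak h+\Lambda_s>0$ for $t<n_*$ and $e^{-\mathfrak hn_*}\le r^s$ for $t=n_*$. We find a parameter $\tau$ with
\[
(\mathfrak m\times\mathfrak m)\{(\omega,\omega')\in\Omega^2:\ |\pi_\tau\omega-\pi_\tau\omega'|\le r\}\le\rho^{-3d}r^se^{o(n)} .
\]
By the Cauchy--Schwarz inequality the left side is at least $1/(4\cN(K^\tau,r))$. This proves \eqref{eq:count}.

For rational $a>0$ and an integer $j\ge1$, let $\cO(a,j)$ be the set of regular Cantor sets with $\cN(K,\delta)>\delta^{-a}$ for some $\delta<1/j$. It is open, since $\cN(\cdot,\delta)$ is lower semicontinuous in the Hausdorff metric. By \eqref{eq:count} with small $\eta$, its closure contains every smooth $K$ with $\dimS K>a$.

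A generic $K$ is a continuity point of the semicontinuous function $\dimS$, and it lies on the boundary of no $\cO(a,j)$. If $a<\dimS K$, such a $K$ is in the closure of $\cO(a,j)$, and hence in $\cO(a,j)$, for every $j$. Thus $\dimUB K\ge\dimS K$. The reverse inequality is the theorem of Feng and Simon quoted in \S\ref{sec:pre}. \qed

\end{document}
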